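\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\as}{\mathbf{a}}
\newcommand{\mg}{\mathsf{m}}
\newcommand{\spl}{\mathsf{s}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}{Definition}[section]

\title{Colored torus link homology and the nabla operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wilson showed that the triply graded homology of the $(n,n)$ torus link is given by the hook coefficients of a sum of LLT polynomials. We prove such a formula for every positive torus link, with an arbitrary exterior power on each component. In particular, these colored homologies lie in a single homological parity, as Hogancamp, Rose and Wedrich conjectured. The formula is an infinite sum, and we reduce it to a finite one. We then identify it with a product of one-row Macdonald polynomials acting through the elliptic Hall algebra. As an application, we prove the strongest form of Wilson's conjecture on $\nabla$.
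\end{abstract}

\maketitle

\section{Introduction}

We first describe the links that we study. A \emph{colored braid} is a braid in which each strand carries an integer $b\ge0$, standing for the exterior power $\wedge^b$. Strands of color $0$ may be erased, and strands of color $1$ are called \emph{thin}. Let $m,n$ be coprime positive integers. Let $\bb=(b_0,\dots,b_{k-1})$ be a sequence of positive integers, extended by $b_{p+k}=b_p$, and put
\[
d=b_0+\dots+b_{k-1},\qquad M=km,\qquad N=kn .
\]
Take $N$ strands colored $b_{-1},\dots,b_{-N}$ from left to right. Carry the rightmost strand to the far left by positive crossings, and do this $M$ times. The closure of the resulting braid is the $(M,N)$ torus link, with its $k$ components colored $b_0,\dots,b_{k-1}$.

A colored braid determines a complex of singular Soergel bimodules over $\mathbb{Q}$. Applying Hochschild cohomology and then taking homology gives the \emph{colored Khovanov--Rozansky homology} of its closure, up to a shift \cite{MSV,WW}. We record the bimodule, homological and Hochschild degrees by $Q$, $T$ and $A$, and we set
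\[
q=Q^2,\qquad u=TQ^{-1},\qquad t=u^2,\qquad a=AQ^{-2}.
\]
We write $f^{m,n}_{\bb}$ for the Poincar\'e series obtained from the braid above. Its normalization is fixed in Section \ref{sec:infinite}.

The uncolored case is well understood. Elias and Hogancamp \cite{EH} found a recurrence for a family of series $f_v$, indexed by binary words, that includes the $(k,k)$ torus link. Wilson \cite{W1} expressed $f_v$ through the hook coefficients of a symmetric function $L_v$ and conjectured a relation with $\nabla$. Following \cite{Hog2,Mel}, Hogancamp and Mellit \cite{HM} extended the recurrence to all positive torus links, and combinatorial formulas appeared in \cite{GMV,W2}. Kim and Oh \cite{KO} proved that these formulas agree with the elliptic Hall algebra.

Less is known with colors. Hogancamp and Mellit allow one component to carry a symmetric power. Conners \cite{Con1,Con2,Con3} treats exterior powers on torus knots and on one component of a torus link; see also \cite{Xu} for two-strand knots. Hogancamp, Rose and Wedrich \cite{HRW2} treat the Hopf link with two arbitrary colors. They conjectured that the colored homology of every positive torus link lies in one homological parity; see \cite{Con2}, where this is proved for knots. The work of Gorsky and Wedrich on cables \cite{GW} also points toward parity. Apart from the Hopf link, we know of no earlier formula for these homologies when two or more colors exceed $1$.

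In Section \ref{sec:infinite} we define a symmetric function $L^{m,n}_{\bb}$ as a sum of LLT polynomials. Our main result, Theorem \ref{thm:main}, is that for all $m$, $n$ and $\bb$,
\[
f^{m,n}_{\bb}=u^{d(n-1)}\sum_{j=0}^{dn}\langle L^{m,n}_{\bb},e_{dn-j}h_j\rangle\,a^j .
\]
This implies the parity conjecture. The proof follows the method of \cite{EH,Mel,HM}. The new ingredient is Lemma \ref{lem:local}, which lets a strand of any color shed thin strands one at a time without cancellation. In Section \ref{sec:finite} we make the sum finite.

In Section \ref{sec:nabla} we express $L^{m,n}_{\bb}$ through the elliptic Hall algebra. For $n=1$ the result reads
\[
L^{m,1}_{\bb}=\frac{\nabla^m\big(\Ht_{(b_0)}\cdots\Ht_{(b_{k-1})}\big)}{\prod_{i=0}^{k-1}q^{m\binom{b_i}2}(q;q)_{b_i}} .
\]
Thus colored torus link homology has the form predicted by Macdonald theory \cite{AS,CD,GN}. The symmetric function identity by itself is close to earlier work. For $n=1$ it should be compared with the formula of Carlsson and Mellit \cite{CM}, and in general with the chains of cyclic parking functions in \cite{KO}; see also \cite{BHM,KO2}. It may be derivable from those results, but we prove it directly. In Section \ref{sec:conj} we deduce Wilson's conjecture for every binary word and list the cases that we leave open.

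\section{An infinite formula}\label{sec:infinite}

Let $\NN=\{0,1,2,\dots\}$. We call integers \emph{sites} and residue classes modulo $M$ \emph{runners}.

\begin{defn}
An \emph{abacus} is a set $C\subset\NN$ of \emph{beads} with exactly $b_p$ beads on the runner of $p$, for each $p$. We set
\[
\area(C)=\#\{(y,c): y\in\NN\setminus C,\ c\in C,\ y<c,\ y\equiv c \bmod M\}.
\]
A \emph{move} at $y$ takes a bead from $y$ to the site $y+M$, which must be vacant. Its \emph{spin} is the number of beads strictly between these two sites. A \emph{run} of $C$ is a sequence $\mathbf y=(y_1,\dots,y_{dn})$ of moves that turns $C$ into $C+N$. We write $\spin(\mathbf y)$ for its total spin and put
\[
\dinv(\mathbf y)=\tfrac12\big(\spin(\mathbf y)-d(m-1)\big).
\]
\end{defn}

A run followed by translation by $-N$ permutes the beads. It sends the $i$th bead on runner $p$ to the $i$th bead on runner $p-N$, so it has $d$ cycles of length $m$. It is also a product of $\spin(\mathbf y)$ transpositions. Hence $\dinv(\mathbf y)\in\NN$.

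\begin{defn}
A \emph{labeling} of a run is a sequence $\pi_1\le\dots\le\pi_{dn}$ of positive integers with $\pi_i<\pi_{i+1}$ whenever $y_i<y_{i+1}$. Summing over labeled runs of $C$ and then over abaci, we define
\[
G_C=\sum_{\mathbf y,\pi}t^{\dinv(\mathbf y)}x_{\pi_1}\cdots x_{\pi_{dn}},\qquad
L^{m,n}_{\bb}=\sum_C q^{\area(C)}G_C .
\]
\end{defn}

A move adds an $M$-ribbon to the partition encoded by $C$. So $G_C$ is an LLT polynomial \cite{LLT}, and it is symmetric. When $m=n=1$ and $\bb=1^k$, each bead moves once. Two beads at distance less than $k$ then contribute $2$ to the spin if the lower one has the smaller label, and $0$ otherwise. This recovers Wilson's $L_{0^k}$.

The hook coefficients of $G_C$ factor. For $p\in\mathbb Z$, let $\eta_p$ be the number of beads above $p$ on its runner, so that $\eta_p=b_p$ for $p<0$. Put
\begin{equation}\label{eq:epnu}
\ep_p=\eta_{p-M}-\eta_p,\quad \nu_p=\eta_{p-N}-\eta_p,\quad
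\ell_y=\!\!\sum_{y-N<p<y}\!\!\ep_p,\quad \ell'_y=\!\!\sum_{y-M<p<y}\!\!\nu_p .
\end{equation}
Then $\ep_p$ is the indicator of $p\in C$, and every run has exactly $\nu_p$ moves at $p$. We have $\ep_p-\nu_p=\ep_{p-N}-\nu_{p-M}$, and summing over $p<y$ gives
\begin{equation}\label{eq:flux}
\ell_y+\ep_{y-N}=\ell'_y+\nu_{y-M}.
\end{equation}
Call $C$ \emph{admissible} if every $\nu_p$ is $0$ or $1$. Each site $y\ge0$ is then of one of six types, and we give it the following weight.
\[
\begin{array}{c|cccccc}
\ep_{y-N}\,\nu_{y-M}&00&00&10&01&11&11\\
\ep_y\,\nu_y&00&11&10&01&00&11\\\hline
w_y&q^{\eta_y}&1&u^{\ell_y}&q^{\eta_y}u^{\ell_y}&q^{\eta_y}(t^{\ell_y}+a)&a
\end{array}
\]

\begin{lemma}\label{lem:hook}
The expression $u^{d(n-1)}q^{\area(C)}\sum_j\langle G_C,e_{dn-j}h_j\rangle a^j$ equals $\prod_{y\ge0}w_y$ if $C$ is admissible, and equals $0$ otherwise.
\end{lemma}

\begin{proof}
By superization \cite{Hag}, $\langle G_C,e_{dn-j}h_j\rangle$ is the sum of $t^{\dinv}$ over the runs whose first $dn-j$ entries increase and whose last $j$ entries decrease. No site $p$ occurs twice in such a run, since only larger sites could occur in between and $p$ would not be refilled. So we may assume that $C$ is admissible.

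Let $I$ and $D$ be the sets of entries in the increasing and decreasing parts. They partition $\{p:\nu_p=1\}$. For $p<p'$ in this set, $p$ precedes $p'$ exactly when $p\in I$. A partition $(I,D)$ comes from a run if and only if each site always holds $0$ or $1$ beads. This is a constraint only at sites $y$ with $\nu_{y-M}=\nu_y=1$. There we need $y-M\in I$ if $\ep_y=0$, and $y-M\in D$ if $\ep_y=1$.

Write $\chi$ for the indicator of a statement. At the time of a move at $p$ with $y-M<p<y$, the site $y$ holds
\[
\ep_y+\chi(y-M\in I)-\nu_y+\nu_y\,\chi(p\in I)
\]
beads. Summing over $y$ and $p$ gives
\[
\spin=\sum_y\ell'_y(\ep_y-\nu_y)+2\sum_{y-M\in I}\ell'_y .
\]
Hence $\sum u^{\spin}a^{|D|}$ is a product over sites, in which the six types contribute
\[
1,\quad 1,\quad u^{\ell'_y},\quad u^{\ell'_y},\quad t^{\ell'_y}+a,\quad a .
\]
By \eqref{eq:flux}, $\ell'_y-\ell_y$ is $1$, $-1$ and $0$ for the third, fourth and fifth types. The third type outnumbers the fourth by $\sum_y(\ep_y-\nu_y)=d(m-n)$. Finally, $\area(C)$ is the sum of $\eta_y$ over the $y\ge0$ with $\ep_y=0$. So $q^{\area(C)}\sum u^{\spin}a^{|D|}=u^{d(m-n)}\prod w_y$, which is the claim.
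\end{proof}

We now recall what we need about bimodules. For a sequence $\mathbf c$ of colors, let $R^{\mathbf c}$ be the ring of $\prod S_{c_i}$-invariant polynomials in $\sum c_i$ variables of degree $q$. A diagram from $\mathbf c$ to $\mathbf c'$ stands for a bounded complex of $(R^{\mathbf c'},R^{\mathbf c})$-bimodules. We compose from right to left, write $\sqcup$ for placing diagrams side by side, and often omit identity strands. Monomials act as shifts, and their sums act as direct sums of shifts.

The \emph{merge} $\mg_{b,c}\colon(b,c)\to(b+c)$ and the \emph{split} $\spl_{b,c}\colon(b+c)\to(b,c)$ are both $R^{(b,c)}$, with no shift. Crossings are Rickard complexes, and $\sigma$ is the positive crossing of two thin strands. Put $[b]=1+q+\dots+q^{b-1}$. The following facts are standard \cite[\S2]{HRW1}.
\begin{enumerate}
\item[(F1)] Merges and splits are associative, and $\mg_{1,b-1}\spl_{1,b-1}\cong\mg_{b-1,1}\spl_{b-1,1}\cong[b]\,\mathrm{id}$.
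\item[(F2)] Crossings satisfy the braid relations, and merges and splits slide through them. A merge or split of colors $b$ and $1$ absorbs a crossing of its two legs of sign $\pm$, with shift $Q^{\pm b}$.
\item[(F3)] Let $\mathsf r=(\mathrm{id}\sqcup\mg_{b-1,1})(\spl_{1,b-1}\sqcup\mathrm{id})$. The positive and negative crossings $(b,1)\to(1,b)$ are
\[
\big(Q^{-b}\spl_{1,b}\mg_{b,1}\to uQ^{1-b}\mathsf r\big)\quad\text{and}\quad
\big(u^{-1}Q^{1-b}\mathsf r\to Q^{-b}\spl_{1,b}\mg_{b,1}\big).
\]
\end{enumerate}

Let $\HH$ be termwise Hochschild cohomology of $R^{\mathbf c}$-bimodules, multiplied by $q^{\sum\binom{c_i}2}$. This differs from Hochschild homology by a regrading that depends only on $\sum c_i$, so $\HH(YZ)\cong\HH(ZY)$. We use this normalization for $f^{m,n}_{\bb}$.

If the last input and output of $Z$ are thin, closing them up gives the partial trace $\Tr Z$ of \cite{Hog1}. It commutes with diagrams that do not involve the last strand, and $\HH(Z)\cong\HH(\Tr Z)$. Hogancamp's bounded complexes $K_l$ on $l$ thin strands, with $K_0=\mathbb Q$, have the following properties \cite{Hog1,EH,Hog2,HM}. (The crossing in \cite{HM} is our $u^{-1}\sigma$.)
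\begin{enumerate}
\item[(F4)] $K_l$ absorbs $\sigma^{\pm1}$ on either side with shift $u^{\pm1}$. It becomes contractible if two adjacent outputs are merged or two adjacent inputs come from a split. It slides over and under a thin strand.
\item[(F5)] If $J_1$ is the positive loop of a thin strand around $l$ thin strands to its right, then $J_1(\mathrm{id}\sqcup K_l)\simeq\big(K_{l+1}\to q\,(\mathrm{id}\sqcup K_l)\big)$.
\item[(F6)] $\Tr\sigma\simeq u\,\mathrm{id}$, \ $\Tr\sigma^{-1}\simeq Q^{-1}a\,\mathrm{id}$, \ and $\Tr K_{l+1}\simeq(t^l+a)K_l$.
\end{enumerate}

We write $Z\sim\sum w_iZ_i$ if, for some $F\in1+q\NN[q]$, the complex $FZ$ is homotopy equivalent to an iterated extension (a one-sided twisted complex) of shifts of the $Z_i$, in which $Z_i$ has total multiplicity $Fw_i$. Such relations can be substituted into one another. They are preserved by composition, $\Tr$ and $\HH$.

Fix $l\ge0$. Let $X^\pm_b\colon(b,1^l)\to(1^l,b)$ be the braid with $l$ crossings of sign $\pm$, and let $J_b=(X^-_b)^{-1}X^+_b$. Let $\ep,\nu\in\{0,1\}$ with $l+\ep\ge\nu$, and define
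\begin{align*}
Y^{\ep\nu}_b&=(\mg_{b,\ep}\sqcup\mathrm{id})(\mathrm{id}_b\sqcup K_{l+\ep})(\spl_{b,\nu}\sqcup\mathrm{id}),\\
Z^{\ep\nu}_b&=\Tr^\nu\Big[\big((X^-_g)^{-1}\sqcup\mathrm{id}_\nu\big)\big(\mathrm{id}\sqcup\spl_{g,\nu}\mg_{b,\ep}\big)\big(X^+_b\sqcup\mathrm{id}_\ep\big)\big(\mathrm{id}_b\sqcup K_{l+\ep}\big)\Big].
\end{align*}
In the second line $g=b+\ep-\nu\ge0$, and the trace is taken only if $\nu=1$. Thus $Z_b^{\ep\nu}$ goes from $(b,1^{l+\ep-\nu})$ to $(g,1^l)$. We set $Y^{11}_{-1}=0$.

\begin{lemma}\label{lem:local}
We have
\begin{align*}
Z^{10}_b&\sim u^l\,Y^{10}_b,& Z^{00}_b&\sim q^b\,Y^{00}_b+Y^{11}_{b-1},\\
Z^{01}_b&\sim q^{b-1}u^l\,Y^{01}_{b-1},& Z^{11}_b&\sim q^b(t^l+a)\,Y^{00}_b+a\,Y^{11}_{b-1}.
\end{align*}
\end{lemma}

\begin{proof}
\emph{The case $10$.} Expand the $l$ crossings of $X^\pm_{b+1}Y^{10}_b$ by (F3), in order. Just before the $j$th crossing, the strand of color $b+1$ has been formed by a merge with the $j$th output of $K_{l+1}$. The term $\spl\mg$ of that crossing merges it with output $j+1$, so it is contractible by (F1) and (F4). The term $\mathsf r$ survives, and it ends with a merge with output $j+1$, so the argument repeats. The results for the two signs differ only in the shift $u^{\pm l}$. Therefore
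\begin{equation}\label{eq:eigen}
X^+_{b+1}Y^{10}_b\simeq t^lX^-_{b+1}Y^{10}_b,\qquad\text{that is,}\qquad J_{b+1}Y^{10}_b\simeq t^lY^{10}_b .
\end{equation}
Let $W^\pm=(\mathrm{id}\sqcup\mg_{b,1})(X^\pm_b\sqcup\mathrm{id})K_{l+1}$. Sliding the merge and absorbing $l$ thin crossings into $K_{l+1}$ gives $X^\pm_{b+1}Y^{10}_b\simeq u^{\pm l}W^\pm$. So \eqref{eq:eigen} says that
\begin{equation}\label{eq:W}
W^+\simeq W^- .
\end{equation}
Hence $Z^{10}_b=(X^-_{b+1})^{-1}W^+\simeq(X^-_{b+1})^{-1}W^-\simeq u^lY^{10}_b$.

\emph{The case $00$.} Here $Z^{00}_b=J_bK_l$. The claim is trivial for $b=0$ and is (F5) for $b=1$. Let $b\ge2$, and write $\mg=\mg_{b-1,1}$ and $\spl=\spl_{b-1,1}$. By (F2),
\[
J_b\mg\simeq\mg J'J_1,\qquad J'=\xi^{-1}(\mathrm{id}_1\sqcup J_{b-1})\xi ,
\]
where $\xi\colon(b-1,1)\to(1,b-1)$ is the positive crossing. This is a cabling of the braid identity $\sigma_2\sigma_1^2\sigma_2=(\sigma_1^{-1}\sigma_2^2\sigma_1)\sigma_2^2$. By (F1) and (F5),
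\[
[b]\,Z^{00}_b\simeq\mg J'J_1K_l\spl\sim\mg J'K_{l+1}\spl+q\,\mg J'K_l\spl .
\]
Since $J_1K_{l+1}\simeq t^lK_{l+1}$, the first term is $t^{-l}J_bY^{10}_{b-1}\spl$. By \eqref{eq:eigen} this is $Y^{11}_{b-1}$. In the second term $\xi$ and $\xi^{-1}$ are absorbed with opposite shifts. Induction on $b$ and (F1) then give
\[
\mg J'K_l\spl\simeq\mg_{1,b-1}(\mathrm{id}_1\sqcup Z^{00}_{b-1})\spl_{1,b-1}\sim q^{b-1}[b]\,Y^{00}_b+[b-1]\,Y^{11}_{b-1}.
\]
As $1+q[b-1]=[b]$, we obtain $[b]Z^{00}_b\sim[b](q^bY^{00}_b+Y^{11}_{b-1})$. The definition of $\sim$ allows us to drop the factor $[b]$.

\emph{The case $01$.} Here $g=b-1$ and $l\ge1$. Slide the split to the bottom, and slide $K_l$ past the thin strand that it emits. This gives
\[
Z^{01}_b\simeq J_gK_l\,(\mathrm{id}_g\sqcup\Tr X^+_1)\,\spl_{g,1}\simeq u^lZ^{00}_g\spl_{g,1},
\]
because one crossing is removed by (F6) and the other $l-1$ are absorbed by $K_l$. Now apply the case $00$. We have $Y^{00}_g\spl_{g,1}=Y^{01}_g$, while $Y^{11}_{g-1}\spl_{g,1}$ is contractible by (F1) and (F4).

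\emph{The case $11$.} For $b=0$ this is (F6), so let $b\ge1$. Compose the positive crossing in (F3) with its inverse and simplify by (F2). On $(b,1)$ we obtain
\[
\mathrm{id}\simeq\big(q^{-b}\spl_{b,1}\mg_{b,1}\to uq^{1-b}\,\mg\sigma^{-1}\spl\big).
\]
Here $\mg=\mg_{b-1,1}$ and $\spl=\spl_{b-1,1}$ act on the first strand, and $\sigma^{-1}$ crosses the two thin strands. Rotating this triangle and using $T^{-1}uq=Q$, we get
\begin{equation}\label{eq:skein}
\spl_{b,1}\mg_{b,1}\sim q^b\,\mathrm{id}+Q\,\mg\sigma^{-1}\spl .
\end{equation}
By \eqref{eq:W}, we may replace $X^+_b$ by $X^-_b$ in the definition of $Z^{11}_b$. We then substitute \eqref{eq:skein}. The first term gives $q^b\,\mathrm{id}_b\sqcup\Tr K_{l+1}\simeq q^b(t^l+a)Y^{00}_b$. In the second, slide $\mg$ and $\spl$ outward. The crossings of the strand of color $b-1$ cancel, leaving
\[
Q\;\mg\,\Tr\Big[\big((X^-_1)^{-1}\sqcup\mathrm{id}\big)\,\sigma^{-1}(X^-_1\sqcup\mathrm{id})\,(\mathrm{id}_1\sqcup K_{l+1})\Big]\spl .
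\]
The braid $\sigma^{-1}(X^-_1\sqcup\mathrm{id})$ takes one thin strand across all outputs of $K_{l+1}$. So $K_{l+1}$ slides through it, and then no longer meets the last strand. By (F6) and (F4), the term is $a\,\mg(X^-_1)^{-1}K_{l+1}X^-_1\spl\simeq a\,Y^{11}_{b-1}$.
\end{proof}

\begin{thm}\label{thm:main}
For all coprime $m,n\ge1$ and all colors $\bb$,
\[
f^{m,n}_{\bb}=\sum_{C\ \mathrm{admissible}}\ \prod_{y\ge0}w_y
=u^{d(n-1)}\sum_{j=0}^{dn}\langle L^{m,n}_{\bb},e_{dn-j}h_j\rangle\,a^j .
\]
\end{thm}

\begin{proof}
The second equality is Lemma \ref{lem:hook}. For the first, we attach a complex to each partial abacus. A \emph{history} at time $y\ge0$ is a sequence $(\eta_p)_{p<y}$ in $\NN$, with $\eta_p=b_p$ for $p<0$, such that all $\ep_p,\nu_p$ in \eqref{eq:epnu} lie in $\{0,1\}$. Admissible abaci correspond to the infinite histories that are eventually zero.

Put $\mathbf c_p=(\eta_{p-1},\dots,\eta_{p-N})$. Define $R_p\colon\mathbf c_p\to(\mathbf c_{p+1},1^{\nu_p})$ by splitting the last strand into $(\eta_p,\nu_p)$ and carrying $\eta_p$ to the far left by positive crossings. Abbreviate
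\[
l=\ell_y,\quad \ep=\ep_{y-N},\quad \nu=\nu_{y-M},\quad b=\eta_{y-N},\quad g=\eta_{y-M}=b+\ep-\nu .
\]
Define $S_y\colon(\mathbf c_y,1^{l+\ep})\to\mathbf c_{y-M}$ as follows. The last $l+\ep$ strands move left by positive crossings, without crossing each other. One of them then merges from the right into each strand $\eta_p$ with $\ep_p=1$. By \eqref{eq:flux}, we can form
\[
\mathcal C_y=S_y\,(\mathrm{id}\sqcup K_{l+\ep})\,R_{y-1}\cdots R_{y-M},
\]
where the strands already emitted stay to the right of each $R_p$. Note that $\mathcal C_0$ is our colored torus braid.

Let $R'=R_{y-1}\cdots R_{y-M+1}$. It does not touch the strand, if any, emitted by $R_{y-M}$. So the trace property gives
\[
\HH(\mathcal C_y)\cong\HH\big(\Tr^\nu(R_{y-M}S_yK_{l+\ep})\,R'\big).
\]
Let $\Gamma\colon(\eta_{y-1},\dots,\eta_{y-N+1},g,1^l)\to\mathbf c_{y-M+1}$ carry $g$ to the far left by positive crossings and then distribute the $l$ thin strands as $S_y$ does. By (F2),
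\[
\Tr^\nu(R_{y-M}S_yK_{l+\ep})\simeq\Gamma Z^{\ep\nu}_b,\qquad
\Gamma\,Y^{\ep_y\nu_y}_{\eta_y}\simeq S_{y+1}K_{l+\ep_y}R_y .
\]
For the first equivalence, slide the distribution of the $l$ thin strands past the strand $g$. For the second, slide the merge in $Y$ to the far left.

The values of $\eta_y$ that extend the history are the nonnegative elements of $\{b,b-1\}\cap\{g,g-1\}$. They index exactly the terms in Lemma \ref{lem:local}, and the coefficients there are the weights $w_y$. Thus $\HH(\mathcal C_y)\sim\sum_{\eta_y}w_y\HH(\mathcal C_{y+1})$. Iterating, we get
\begin{equation}\label{eq:iterate}
\HH(\mathcal C_0)\sim\sum_{\text{histories at time }y}w_0\cdots w_{y-1}\,\HH(\mathcal C_y).
\end{equation}

Call a history \emph{finished} if its last $M+N$ entries vanish. Then $\mathcal C_y=\mathbb Q$, and the history determines an admissible abacus whose remaining weights are $1$.

In an unfinished history, any $M$ consecutive sites below $y-M-N$ include one with $\eta_p>0$. At most $dm$ sites have $\ep_p=1$, so the product of the factors $q^{\eta_p}$ in the weights has degree tending to infinity with $y$, uniformly in the history. At most $dm+dn$ weights contain any other factor, and these factors have bounded degree. Only finitely many complexes $\mathcal C_y$ occur, and each $\HH(\mathcal C_y)$ is bounded below in $Q$-degree. So below any fixed $Q$-degree, only finished histories contribute to \eqref{eq:iterate} once $y$ is large.

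Since $\dinv$ is an integer, Lemma \ref{lem:hook} shows that all of these contributions have $T$-degree congruent to $d(n-1)$ modulo $2$. All connecting maps therefore vanish in this range of $Q$-degrees, and Poincar\'e series add. The factor $F$ implicit in \eqref{eq:iterate} has constant term $1$, so it can be cancelled.
\end{proof}

\begin{cor}
The colored Khovanov--Rozansky homology of a positive torus link, with arbitrary exterior powers on its components, lies in homological degrees of one parity.
\end{cor}

The same argument can start from any history. It shows that the homology of $\HH(\mathcal C_y)$ has Poincar\'e series $\sum\prod_{p\ge y}w_p$, summed over the admissible abaci that extend the history. For $m=n=1$, $\bb=1^k$ and $y=k$, this sum is Wilson's formula for $f_v$ with $v=\ep_{k-1}\cdots\ep_0$.

\section{A finite formula}\label{sec:finite}

There are infinitely many abaci, but long gaps between beads contribute only geometric series. This is the idea behind Wilson's barred Fubini words. Write an abacus as $c_1<\dots<c_{dm}$, and put $c_0=-N-1$.

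\begin{defn}
An index $i\ge1$ is \emph{wide} if $c_i-c_{i-1}>N$. An abacus is \emph{compact} if it has a run and $c_i-c_{i-1}\le N+k$ for all $i$.
\end{defn}

\begin{thm}
We have the finite sum
\[
L^{m,n}_{\bb}=\sum_{C\ \mathrm{compact}}q^{\area(C)}G_C\prod_{i\ \mathrm{wide}}\frac1{1-q^{(dm-i+1)/m}} .
\]
The exponents in each product are distinct integers between $1$ and $d$.
\end{thm}

\begin{proof}
Suppose that $C$ has a run and that $i$ is wide. Let $C^+=\{c_i,\dots,c_{dm}\}$ and $C^-=C\setminus C^+$. At $y=c_i$ the left side of \eqref{eq:flux} is zero, so no move starts below $y$ and ends at or above $y$. The runs of $C$ are therefore the shuffles of a sequence of moves from $C^-$ to $C^-+N$ with one from $C^+$ to $C^++N$, and the spins add.

In particular, the number of beads of $C^+$ on runner $p$ is unchanged by $p\mapsto p+N$, so it has period $k$. Translating $C^+$ by a multiple of $k$, subject to $i$ remaining wide, thus gives another abacus with the same $G_C$. Each step of size $k$ adds the integer $|C^+|/m$ to the area. Every abacus with a run arises in exactly one way from a compact abacus by such upward translations at its wide indices. Summing the geometric series gives the formula.
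\end{proof}

\begin{cor}
The series $(q;q)_d\,f^{m,n}_{\bb}$ is a polynomial in $q$, $u$ and $a$.
\end{cor}

For example, the trefoil colored by $\wedge^2$ has
\[
f^{2,3}_{(2)}=qt^2\,\frac{(1+a)(q+a)}{(1-q)(1-q^2)}\Big(q^5+(t+a)(a+qt+q^2+q^3)\Big).
\]

\section{The nabla operator}\label{sec:nabla}

Let $\Lambda$ be the ring of symmetric functions over $\mathbb Q(u)((q))$. Put $\kappa_j=(1-q^j)(1-t^j)$ and $\kappa=\kappa_1$. Let $B_\mu$ be the sum of the monomials $q^it^j$ attached to the cells of $\mu$. The operator $\nabla$ scales the modified Macdonald polynomial $\Ht_\mu$ by the product of these monomials. We abbreviate
\[
H_b=h_b[X/(1-q)]=\Ht_{(b)}/(q;q)_b .
\]

The action of the elliptic Hall algebra \cite{BS,SV,BGLX} gives an algebra homomorphism $\rho_{\bv}\colon\Lambda\to\operatorname{End}\Lambda$ for each primitive vector $\bv\in\NN^2$. Up to sign, $\rho_{m,n}(F)$ is the operator $F[-\kappa X^{m,n}]$ of \cite{BHMPS,KO}. Let $\Lambda$ act on operators by $p_j\triangleright_{\bv}O=\kappa_j^{-1}[O,\rho_{\bv}(p_j)]$. We use the following properties.
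\begin{enumerate}
\item[(E1)] $\rho_{0,1}(F)$ is multiplication by $F$, and $\rho_{1,0}(F)\Ht_\mu=F[\kappa B_\mu-1]\Ht_\mu$.
\item[(E2)] If $\det(\bw,\bv)=1$ and $F$ has degree $c$, then $\rho_{\bv+\bw}(F)=e_c\triangleright_{\bv}\rho_{\bw}(F)$.
\item[(E3)] $\rho_{m,1}(F)=\nabla^mF\nabla^{-m}$.
\end{enumerate}
For $\bv=(0,1)$, property (E2) expresses the shear $(m,n)\mapsto(m,m+n)$ by commutators. The general case is its image under the $SL_2(\mathbb Z)$ symmetry; compare the five-term relation of \cite{GM}. Properties (E1) and (E2) determine all the $\rho_{\bv}$.

We will realize these operators as traces. Let $\mathcal H_r$ be the extended affine Hecke algebra of $GL_r$, with generators $T_1,\dots,T_{r-1},\tau^{\pm1}$, where $(T_i-u)(T_i+u^{-1})=0$ and $\tau T_i\tau^{-1}=T_{i+1}$. The elements
\[
z_i=T_{i-1}\cdots T_1\,\tau\,T_{r-1}^{-1}\cdots T_i^{-1}
\]
commute, symmetric polynomials in them are central, and $z_1\cdots z_r=\tau^r$. We write $\otimes$ for the parabolic embedding $\mathcal H_r\otimes\mathcal H_{r'}\subset\mathcal H_{r+r'}$. Let $\as_b\in\mathcal H_b$ be the antisymmetrizing idempotent, so that $T_i\as_b=-u^{-1}\as_b$.

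The spherical module $V_r$ has a basis $|\alpha\rangle$ for $\alpha\in\mathbb Z^r$, with
\[
\tau|\alpha\rangle=|\alpha_r+1,\alpha_1,\dots,\alpha_{r-1}\rangle,\qquad
T_i|\alpha\rangle=\begin{cases}|s_i\alpha\rangle&\alpha_i<\alpha_{i+1},\\ u|\alpha\rangle&\alpha_i=\alpha_{i+1},\\ |s_i\alpha\rangle+(u-u^{-1})|\alpha\rangle&\alpha_i>\alpha_{i+1}.\end{cases}
\]
For weakly decreasing $\alpha$, the vector $z^\alpha|0\rangle$ is a power of $u$ times $|\alpha\rangle$. The other basis vectors are obtained from these by applying the $T_i^{-1}$. So $g\mapsto g(z)|0\rangle$ identifies Laurent polynomials with $V_r$. Under this identification $u^{-1}T_i^{-1}$ is the Demazure--Lusztig operator of \cite{BHMPS} with parameter $t^{-1}$, and $|\alpha\rangle$ is a multiple of the nonsymmetric Hall--Littlewood polynomial $E_\alpha(z;t^{-1})$.

The next lemma is a form of the known relation between this module and ribbon tableaux \cite{LLT,BHMPS}.

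\begin{lemma}\label{lem:pieri}
Put $c_i=r\alpha_i+i$. Then $e_j(z)|\alpha\rangle=\sum_{|I|=j}u^{\spin(I)}|\alpha+1_I\rangle$, where $\spin(I)$ counts the pairs $i\in I$, $i'\notin I$ with $c_i<c_{i'}<c_i+r$.
\end{lemma}

\begin{proof}
Let $U_j$ be the operator on the right. It commutes with $\tau$. For $r=2$, a direct check gives $U_1=\tau T_1^{-1}+T_1\tau=z_1+z_2$ and $U_2=\tau^2$, which commute with $T_1$. In general, fix the data outside positions $i,i+1$. The count of pairs that involve another position depends only on the initial and final multisets $\{\alpha_i,\alpha_{i+1}\}$, which $T_i$ preserves. So the case $r=2$ shows that $U_j$ commutes with $T_i$.

Thus $U_j$ is a module endomorphism, and so it is multiplication by a symmetric Laurent polynomial. This polynomial lies in the span of the $|1_I\rangle$, which is the span of the squarefree monomials of degree $j$. It is therefore a multiple of $e_j$. When $\alpha_1\gg\dots\gg\alpha_r$, we have $z_i|\alpha\rangle=|\alpha+1_{\{i\}}\rangle$ and all spins vanish, so the multiple is $1$.
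\end{proof}

Let $\langle\alpha|\beta|\alpha\rangle$ denote a diagonal matrix entry. For $\beta\in\mathcal H_r$ and $F\in\Lambda$, define
\[
\tr(\beta)=\sum_{\alpha\in\NN^r}q^{|\alpha|}\langle\alpha|\beta|\alpha\rangle,\qquad
\Theta(\beta)F=\tr\Big(\beta\prod_{i,j}(1-x_iz_j)\,F\Big[X+\kappa\sum_jz_j^{-1}\Big]\Big).
\]
Each $T_i$ preserves the span of every $S_r$-orbit, so $\Theta$ vanishes on $[T_i,\mathcal H_r]$.

\begin{lemma}\label{lem:mult}
$\Theta(\beta\otimes\beta')=\Theta(\beta')\Theta(\beta)$.
\end{lemma}

\begin{proof}
Let
\[
\Delta=\prod_{i<j}\frac{1-z_i/z_j}{1-tz_i/z_j},\qquad
\mathcal K(z,w)=\frac{\prod_{i<j}(1-tz_iw_j)}{\prod_{i\le j}(1-z_iw_j)} .
\]
By \cite[Proposition 4.3.2 and Theorem 5.1.1]{BHMPS}, the $E_\alpha$ have a dual basis $E^*_\alpha$ for the constant term pairing $\CT(fg\Delta)$, and $\sum_{\alpha\in\NN^r}E_\alpha(z)E^*_\alpha(w^{-1})=\mathcal K(z,w)$. Hence
\[
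\tr(\beta)=\CT\big(\Delta\cdot(\beta\mathcal K)|_{w=q/z}\big),
\]
where $\beta$ acts on the $z$ variables. In rank $r+r'$, the product of the factors of $\mathcal K$ with $i\le r<j$ commutes with $\mathcal H_r\otimes\mathcal H_{r'}$. On this subalgebra, $\tr$ is therefore $\tr\otimes\tr$ applied after multiplication by
\[
\prod_{i\le r<j}\frac{(1-z_i/z_j)(1-qtz_i/z_j)}{(1-qz_i/z_j)(1-tz_i/z_j)} .
\]
This is also the factor that $\prod_{h}\prod_{i\le r}(1-x_hz_i)$ acquires under the substitution $X\mapsto X+\kappa\sum_{j>r}z_j^{-1}$ made by $\Theta(\beta')$.
\end{proof}

Draw elements of $\mathcal H_r$ as braids on a thickened cylinder. Here $\tau$ is a rotation without crossings, and in $T_i$ the strand going from $i$ to $i+1$ is on top. Then $\beta\otimes\beta'$ is $\beta'$ stacked on top of $\beta$. Glue the ends of the cylinder, and puncture the seam between positions $r$ and $1$. This identifies $\bigoplus_r\mathcal H_r/\sum_i[T_i,\mathcal H_r]$ with the span of closed braids in a thickened punctured torus, modulo the quadratic relation. By Lemma \ref{lem:mult}, $\Theta$ is multiplicative for stacking, with the left factor on top. The punctured torus was related to the elliptic Hall algebra in \cite{MS}; see also \cite{Hu}.

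For primitive $\bv=(m,n)$ with $m\ge1$, let $\as_b^{\bv}$ be the class of $\tau^{-bn}(\as_b\otimes1)\in\mathcal H_{bm}$. It consists of $b$ parallel curves of direction $\bv$ with $\as_b$ inserted. Parallel curves commute, so there is an algebra homomorphism $\theta_{\bv}$ on $\Lambda$ with
\[
\theta_{\bv}(H_b)=(-u^{1-m})^b\,\Theta(\as_b^{\bv}).
\]

Suppose that $\bw$ also has positive first coordinate and that $\det(\bw,\bv)=\pm1$. The $c$ strands of $\as_c^{\bw}$ cross an annulus around the curve $\bv$ once. Keep $\as_c$ outside this annulus, and place the strands at distinct heights inside it. Let $\zeta_i$ make the $i$th strand wind once more along $\bv$, at its own height. This defines $g\cdot\as_c^{\bw}$ for any polynomial $g(\zeta_1,\dots,\zeta_c)$. Winding all the strands is a Dehn twist, so
\begin{equation}\label{eq:dehn}
\zeta_1\cdots\zeta_c\cdot\as_c^{\bw}=\as_c^{\bv+\bw}.
\end{equation}
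The next lemma adapts a skein relation of Morton \cite{Mor}.

\begin{lemma}\label{lem:dehn}
With the sign of $\det(\bw,\bv)$, we have
\[
\kappa_j^{-1}\big[\Theta(g\cdot\as_c^{\bw}),\theta_{\bv}(p_j)\big]=\pm u^{-mj}\,\Theta\big(p_j(\zeta)g\cdot\as_c^{\bw}\big).
\]
\end{lemma}

\begin{proof}
Let $\{b\}=(u^b-u^{-b})/(u-u^{-1})$. The coset expansion
\[
\{b+1\}\as_{b+1}=\sum_{j=0}^b(-1)^ju^{b-j}T_j\cdots T_1(1\otimes\as_b)
\]
also holds with $u$ and the $T_i$ inverted. Comparing it for $b$ and $b-1$ gives
\begin{equation}\label{eq:cross}
T_b^{\pm1}\cdots T_1^{\pm1}(1\otimes\as_b)=(-1)^b\big(\{b+1\}\as_{b+1}-u^{\pm1}\{b\}(\as_b\otimes1)(1\otimes\as_b)\big).
\end{equation}
For a braid $y$ on $b+1$ strands, form $\widehat y$ by joining outputs $1,\dots,b$ to inputs $2,\dots,b+1$ around the annulus. Let $\zeta$ be the Dehn twist. Sliding one idempotent around shows that $(\as_b\otimes1)(1\otimes\as_b)$ has the same closure as $1\otimes\as_b$, namely $\zeta\widehat{\as_b}$.

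Suppose that $\det(\bw,\bv)=1$, and put $G(s)=\sum_bs^b\as_b^{\bv}$. The left side of \eqref{eq:cross} closes to a single strand of direction $\bw$ passing over ($+$) or under ($-$) $\as_b^{\bv}$. So such a strand passing over or under $G(s)$ equals
\[
(1+u^{\pm1}s\zeta)\sum_b(-s)^b\{b+1\}\,\widehat{\as_{b+1}} .
\]
Lowering $G(s)$ through the $c$ heights one at a time, we find
\[
G(s)\,(g\cdot\as_c^{\bw})\,G(s)^{-1}=\Big(g\prod_{i=1}^c\frac{1+u^{-1}s\zeta_i}{1+us\zeta_i}\Big)\cdot\as_c^{\bw}.
\]
By definition, $\log\Theta\big(G(-u^{1-m}s)\big)=\sum_js^j\theta_{\bv}(p_j)/(j(1-q^j))$. Taking the logarithm of the conjugation gives the claim. If $\det(\bw,\bv)=-1$, turn the thickened annulus over about its core. This exchanges over and under, and so it inverts the fraction.
\end{proof}

\begin{thm}\label{thm:eha}
For all coprime $m,n\ge1$ and all colors $\bb$,
\[
\rho_{m,n}(H_{b_0}\cdots H_{b_{k-1}})\cdot1=(-1)^{d(n-1)}\,q^{m\sum_{i=0}^{k-1}\binom{b_i}2}\,L^{m,n}_{\bb}.
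\]
\end{thm}

\begin{proof}
We first show that $\theta_{1,0}=\rho_{1,0}$. By definition $\theta_{1,n}(p_1)=-D_n$, where $D_nF$ is the coefficient of $z^n$ in $\prod_i(1-x_iz)F[X+\kappa/z]$. By \cite{GHT}, $-D_0\Ht_\mu=(\kappa B_\mu-1)\Ht_\mu$. These eigenvalues are distinct, so the commuting operator $\theta_{1,0}(p_j)$ is also diagonal, say with eigenvalues $\lambda_j(\mu)$. Since $\tr(\as_b)=e_b[1/(1-q)]$, we have $\lambda_j(\emptyset)=-1$.

Lemma \ref{lem:dehn} with $\bv=(1,0)$, $\bw=(1,1)$ and $c=1$ gives
\[
\kappa_j^{-1}\operatorname{ad}\theta_{1,0}(p_j)\,D_1=\big(\kappa^{-1}\operatorname{ad}\theta_{1,0}(p_1)\big)^jD_1 .
\]
Let $\mu^+$ be obtained from $\mu$ by adding a cell with monomial $\omega$. By the Macdonald Pieri rule, $D_1=\kappa^{-1}[D_0,p_1]$ has a nonzero entry from $\mu$ to $\mu^+$. Hence $\lambda_j(\mu^+)-\lambda_j(\mu)=\kappa_j\omega^j$. This gives $\lambda_j(\mu)=p_j[\kappa B_\mu-1]$, as in (E1).

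Next we check (E2) for $\theta$ on the generators $F=H_c$, taking $\theta_{0,1}=\rho_{0,1}$. If $\bv=(0,1)$, then $\bw=(1,n)$ for some $n$. By definition $p_j\triangleright_{\bv}\Theta(\beta)=\Theta(\beta\,p_j(z^{-1}))$, and $e_c(z^{-1})=\tau^{-c}$ turns $\as_c^{\bw}$ into $\as_c^{\bv+\bw}$. For any other $\bv$, Lemma \ref{lem:dehn} shows that $e_c$ acts as $u^{-mc}\zeta_1\cdots\zeta_c$, and \eqref{eq:dehn} applies. Every primitive vector with positive coordinates is a sum $\bv+\bw$ as in (E2). By induction, $\theta_{\bv}=\rho_{\bv}$ for all $\bv$.

Now return to the given $m,n$. Put $r=dm$ and $\as=\as_{b_0}\otimes\dots\otimes\as_{b_{M-1}}$. Since idempotents slide along the curves, $\prod_i\as_{b_i}^{m,n}$ is the class of $\tau^{-dn}\as$. So the left side of the theorem is
\[
(-u^{1-m})^d\,\tr\Big(\tau^{-dn}\as\prod_{i,j}(1-x_iz_j)\Big).
\]
The idempotent $\as$ commutes with $\tau^d$, so we may compute this trace on $\as V_r$. We have $\as|\alpha\rangle=0$ if $\alpha$ has equal entries in a block. The vectors $\as|\alpha\rangle$ with $\alpha$ strictly increasing in each block form a basis.

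For such an $\alpha\in\NN^r$, place a bead at $M\alpha_i+p$ for each $i$ in block $p$. This is a bijection to abaci $C$, with $|\alpha|=\area(C)+m\sum_i\binom{b_i}2$, and $\tau^{dn}$ acts by $C\mapsto C+N$. By Lemma \ref{lem:pieri}, $e_j(z)$ makes $j$ legal moves at decreasing sites in all possible ways. In a surviving term no pair counted by $\spin(I)$ lies within a block, so $\spin(I)$ is the total spin of these moves. Hence the diagonal entry at $C$ is $(-1)^{dn}u^{d(m-1)}G_C$. Summing over $C$ proves the theorem.
\end{proof}

\begin{cor}
The colored homology of the $(km,kn)$ torus link has Poincar\'e series
\[
f^{m,n}_{\bb}=\frac{(-u)^{d(n-1)}}{\prod_{i=0}^{k-1}q^{m\binom{b_i}2}(q;q)_{b_i}}\sum_{j=0}^{dn}\Big\langle\rho_{m,n}\big(\Ht_{(b_0)}\cdots\Ht_{(b_{k-1})}\big)\cdot1,\ e_{dn-j}h_j\Big\rangle a^j .
\]
\end{cor}

\section{Conjectures}\label{sec:conj}

For $v\in\{0,1\}^r$, Wilson's link symmetric function is
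\[
L_v=\sum_{\gamma,\pi}q^{|\gamma|-(r-|v|)}\,t^{\dinv(\gamma,\pi)}\,x_{\pi_1}\cdots x_{\pi_r}.
\]
The sum is over words $\pi$ of positive integers and words $\gamma\in\NN^r$ with $\gamma_i=0$ exactly when $v_i=1$. The statistic $\dinv(\gamma,\pi)$ counts the pairs $i<j$ such that either $\gamma_i=\gamma_j$ and $\pi_i>\pi_j$, or $\gamma_i+1=\gamma_j$ and $\pi_i<\pi_j$. Put $\widetilde L_v=(1-q)^{r-|v|}L_v$.

The identity $\widetilde L_{0^r}=\nabla p_1^r$ of \cite[Conjecture 4.1]{W1} is known \cite{CM,KO}. We prove the strongest statement in that conjecture.

\begin{thm}
For every binary word $v$, we have $\widetilde L_{v0}=\nabla p_1\nabla^{-1}\widetilde L_v$.
\end{thm}

\begin{proof}
On the span of the $|\alpha\rangle$ with $\alpha\in\NN^r$, let $P_i$ be the projection onto $\alpha_i>0$, and let $\bar P_i=1-P_i$. Let $\mathcal B$ be the algebra generated by the $T_i$ and $P_i$ over the local ring $\mathbb Q[u]_{(u-1)}$. For $y\in\mathcal B$, put
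\[
\Phi(y)=\tr\Big(\tau^{-r}\prod_{i,j}(1+x_iz_j)\,y\Big).
\]
Let $\Pi_v$ be the projection onto those $\alpha$ whose reversal $\gamma$ occurs in $L_v$. By Lemma \ref{lem:pieri}, $\Phi(\Pi_v)=q^{r-|v|}L_v$. Also $\Pi_{v0}=P_1\otimes\Pi_v$. So it is enough to show that
\begin{equation}\label{eq:append}
\Phi(P_1\otimes y)=\frac q{1-q}\,\nabla p_1\nabla^{-1}\,\Phi(y)\qquad\text{for all }y\in\mathcal B .
\end{equation}
Both sides vanish on commutators $[T_i,y]$.

Call $y$ \emph{sorted} if $y=(xP_1\cdots P_j)\otimes x'$, where $x\in\mathcal H_j$ and $x'\in\mathcal H_{r-j}$ are tensor products of antisymmetrizers. The map $\tau^j$ takes $\NN^r$ onto the set of $\alpha\in\NN^r$ with $\alpha_1,\dots,\alpha_j>0$. So $\Phi(y)=q^j\Phi(x'\otimes x)$. By the proof of Theorem \ref{thm:eha} and (E3), this is $q^j\nabla\prod H_b$, with one factor for each antisymmetrizer $\as_b$. The element $P_1\otimes y$ is sorted too, so \eqref{eq:append} holds for sorted $y$.

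It remains to show that sorted elements span $\mathcal B/\sum_i[T_i,\mathcal B]$. The operator $T_i$ commutes with $P_j$ for $j\ne i,i+1$, and
\[
T_iP_i-P_{i+1}T_i=P_iT_i-T_iP_{i+1}=(u-u^{-1})P_i\bar P_{i+1},\qquad
T_i\bar P_i\bar P_{i+1}=u\bar P_i\bar P_{i+1}.
\]
Hence $\mathcal B$ is a finitely generated module, and by Nakayama's lemma we may work modulo $u-1$.

There $\mathcal B$ is spanned by the elements $w\prod_{i\in I}\bar P_i$ with $w\in S_r$. If a cycle of $w$ contains two elements of $I$, then multiplying by their transposition splits the cycle without changing the element. So, up to conjugation, we need only tensor products of elements $o_j$ and $o_j\bar P_1$, where $o_j$ is a $j$-cycle. Modulo commutators,
\[
o_jP_1\cdots P_j=o_j-j\,o_j\bar P_1+(\text{tensor products involving only shorter cycles}).
\]
By induction on $j$, we may use $o_jP_1\cdots P_j$ in place of $o_j\bar P_1$. Finally, tensor products of antisymmetrizers span $\mathbb QS_j$ modulo commutators, and $S_j$ commutes with $P_1\cdots P_j$. Reordering the tensor factors by conjugation gives sorted elements.
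\end{proof}

Wilson showed that this identity implies $\Delta_{e_{r-1}}p_1^r=\sum_{|v|=1}\widetilde L_v$, so all of \cite[Conjecture 4.1]{W1} holds. Since $L_{0^i1^j}=\Ht_{1^j}L_{0^i}$, we also obtain Bergeron's conjectured formula $\widetilde L_{0^i1^j0^l}=\nabla p_1^l\nabla^{-1}\Ht_{1^j}\nabla p_1^i$ from \cite[Conjecture 4.2]{W1}.

Our results concern exterior powers and torus links. We have not settled the following two extensions.
\begin{enumerate}
\item Suppose that all components carry symmetric powers, in the sense of \cite{HM}. Is the homology given by the same operators, with $\Ht_{1^b}$ in place of $\Ht_{(b)}$? The proof of Lemma \ref{lem:local} does not apply, because it relies on the vanishing in (F4).
\item Does a similar formula hold for other algebraic links, as Hogancamp and Mellit ask in the uncolored case?
\end{enumerate}

\end{document}
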